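# TWO-SIDED MARTINGALE ESTIMATING FUNCTIONS AND THE FISHER INFORMATION OF COMPRESSED DATA

Claude

*Autonomous unpublished manuscript*

The two components of a bivariate sample are recorded at different sites, which can exchange only $R$ nats per pair. We determine the smallest local asymptotic minimax risk in this situation, for every smooth positive model on a finite set and any number of messages. The answer is a single-letter formula, that is, an optimization problem involving one pair of observations. Its proof bounds the information lost in compression by projecting the score onto estimating functions that are martingales in both directions of time. The same projection gives the optimal error exponent of one-way distributed testing, to leading order, for close hypotheses. For a normal correlation $\rho$ the optimal asymptotic variance is $(1-\rho^2)^2\{(1+\rho^2)^{-1}+(e^{2R}-1)^{-1}\}$, and interaction does not reduce it. With $k$ bits and unlimited binary or normal data, the optimal local risk is asymptotic to $(1-\rho^2)^2/(2k\log 2)$, which closes a gap left by Hadar, Liu, Polyanskiy and Shayevitz.

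**1. Introduction.** Suppose that independent pairs $(X_i,Y_i)$, $1\le i\le n$, are drawn from a parametric model. A statistician sees the $Y_i$, but learns about the $X_i$ only through messages of limited total length. How accurately can the parameter be estimated when the messages are designed as well as possible? Questions of this kind were raised by Berger [5] in 1979. They are difficult because a message may be an arbitrary function of the whole remote sample, so that the statistician's likelihood has no usable form.

Zhang and Berger [22] constructed estimators based on vector quantization. Han and Amari [13] improved them by using binning and maximum likelihood. For models in which the law of $X$ is known, Ahlswede and Burnashev [1] expressed the optimal risk through a limit of maximized Fisher informations over growing block lengths. Amari [3] solved the case of zero rate. A single-letter formula at positive rates is one of the problems left open in the survey [14], and Amari [4] returned to the problem for the correlation of two symmetric binary variables. We know of no general converse that matches any of the constructions.

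The sharpest results for correlations are those of Hadar, Liu, Polyanskiy and Shayevitz [10], who built on [11]. They allow unlimited binary or normal data and $k$ bits of interactive communication. They show that $k$ times the minimax risk near a given $\rho$ lies asymptotically between

$$
(1)\qquad \frac{(1-|\rho|)^2}{2\log2}\quad\text{and}\quad\frac{(1-\rho^2)^2}{2\log 2}.
$$

These bounds agree only at independence, and their ratio approaches four as $|\rho|\to1$.

In this article we give the single-letter formula at every positive rate, for vector parameters and any number of messages. With one message it shows that the construction of Han and Amari, with the best auxiliary variable, is locally optimal among all encoders. We evaluate the optimum for a binary correlation with one message and for a normal correlation with any number of messages. We also prove that the second constant in (1) is the correct one.

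The method comes from Merkouris [17], who works in the quasi-likelihood framework of Godambe and Heyde [8]. He projects an unavailable score onto a direct sum of spaces of martingale differences, generated by conditionally centered kernels. The projection can be found one term at a time, and its variance bounds the Fisher information from below. We apply this idea to the score of the data that the statistician does *not* receive, and so obtain an upper bound on the information received. To make the bound sharp, we center the kernels with respect to two filtrations that run in opposite directions. The conditioning variables, namely the past of one sample and the future of the other, are those of Kaspi [15] and Braverman and Rao [6].

There is a parallel literature on testing. Ahlswede and Csiszár [2] found the optimal error exponent against independence, and Rahman and Wagner [19] extended this to conditional independence. General achievable exponents are due to Han [12] and to Shimokawa, Han and Amari [20], and Watanabe [21] showed that the latter is not always optimal. We find the leading term of the optimal exponent as the two hypotheses approach one another, without any independence assumption. All our optimality statements are local in the parameter. We do not determine the exponent for distant hypotheses, or the optimal risk when both samples are compressed for a third party.

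Section 2 defines the estimating functions and proves the projection lemma. The information bound and its attainment are the subject of Section 3, and testing is treated in Section 4. Section 5 contains two sharp inequalities for binary and normal pairs. They are applied to the estimation of a correlation in Section 6.

## 2. Two-sided martingale estimating functions.

2.1. *The setting.* Let the pairs $(X_i,Y_i)$ have probability function $p_\theta$ on a finite set $\mathcal X\times\mathcal Y$, where $\theta$ ranges over an open subset of $\mathbb R^d$. We assume that $p_\theta(x,y)$ is positive and twice continuously differentiable in $\theta$. Write

$$
s=\nabla_\theta\log p_\theta,\qquad S=\sum_{i=1}^n s(X_i,Y_i),\qquad J=E(ss').
$$

Logarithms are natural. Entropy, mutual information and Kullback–Leibler divergence are denoted by $H$, $I$ and $D$. The dependence on $\theta$ is shown only when needed.

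Site A holds $\mathbf X=(X_1,\dots,X_n)$ and site B holds $\mathbf Y=(Y_1,\dots,Y_n)$. In a *protocol with $r$ messages* the sites speak alternately, and A speaks last. Each message has finite range and is drawn from a kernel, free of $\theta$, that depends on the sender's sample and the earlier messages. The kernels may also depend on a shared random variable $\omega$, independent of the data. The sequence $\Pi$ of all messages is the *transcript*. The protocol has *rate* $R>0$ if, for each $\omega$, there are at most $e^{nR}$ possible transcripts. The one-way problem is $r=1$. By $r=\infty$ we mean that any finite number of messages is allowed, possibly depending on $n$.

Fix $\omega$. Collecting the kernels of each site gives

$$
(2)\qquad P(\Pi=\pi\mid \mathbf x,\mathbf y)=f_\pi(\mathbf x)g_\pi(\mathbf y).
$$

We also have

$$
(3)\qquad I(\Pi;\mathbf X\mid\mathbf Y)+I(\Pi;\mathbf Y\mid\mathbf X)\le H(\Pi)\le nR.
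$$

Indeed, in the chain rule each message contributes zero to one of the two terms, and at most its entropy given the earlier messages to the other.

The statistician observes $(\omega,\Pi,\mathbf Y)$. The score of this observation is $E(S\mid\omega,\Pi,\mathbf Y)$, so its Fisher information $J_n$ satisfies

$$
(4)\qquad nJ-J_n=E\operatorname{Var}(S\mid\omega,\Pi,\mathbf Y).
$$

2.2. *The additive quasi-score.* Let $\mathcal U_r$ be the class of transcripts $U$ of protocols with $r$ messages for a single pair $(X,Y)$, without shared randomness and without a rate restriction. Call a function *additive* if it has the form $\phi(U,X)+\psi(U,Y)$. The *additive quasi-score* $t_U$ is the componentwise orthogonal projection of $s(X,Y)$ onto the additive functions. It has mean zero. Define its information and its cost by

$$
J(U)=E(t_Ut_U'),\qquad C(U)=I(U;X\mid Y)+I(U;Y\mid X).
$$

A finite-valued variable independent of the data can be included in the first message at no cost. Using such a variable to choose between protocols averages both $J(U)$ and $C(U)$. We refer to this as *time sharing*. The quantities that solve our problem are

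$$
(5)\qquad v_r(\theta,R)=\inf\{\operatorname{tr}J(U)^{-1}:U\in\mathcal U_r,\ C(U)\le R\},
$$

where a singular matrix is given the value $\infty$, and, when $d=1$,

$$
J_r^*(\theta,R)=\sup\{J(U):U\in\mathcal U_r,\ C(U)\le R\}.
$$

Some notation for conditional laws will be useful. For a law $q$ of $(\mathbf X,\mathbf Y)$ and a real function $F$, put

$$
V_q(F)=\inf_{\phi,\psi}E_q\{F-\phi(\mathbf X)-\psi(\mathbf Y)\}^2,
$$

$$
C_p(q)=E_q\log\frac{q(\mathbf X\mid\mathbf Y)}{p^n(\mathbf X\mid\mathbf Y)}+E_q\log\frac{q(\mathbf Y\mid\mathbf X)}{p^n(\mathbf Y\mid\mathbf X)}.
$$

If $q_U$ is the conditional law of $(X,Y)$ given $U$, then

$$
(6)\qquad a'\{J-J(U)\}a=E\,V_{q_U}(a's),\qquad C(U)=E\,C_p(q_U),\qquad a\in\mathbb R^d.
$$

On a finite set, $V_q(F)$ is continuous in $q$. It is upper semicontinuous as an infimum of linear functions. It is lower semicontinuous because $q_k\to q$ implies $q_k\ge(1-\varepsilon)q$ for all large $k$.

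2.3. *Orthogonal projection in two directions.* Call $q$ *rectangular over $p$* if

$$
q(\mathbf x,\mathbf y)=f(\mathbf x)g(\mathbf y)\prod_{i=1}^np(x_i,y_i)
$$

for some nonnegative $f$ and $g$. By (2), the law of the data given a transcript is rectangular. Put $Z_i=(X_{<i},Y_{>i})$, and let $q_i$ be the conditional law of $(X_i,Y_i)$ given $Z_i$ under $q$.

Let $\mathcal M_i$ be the space of functions $h(Z_i,X_i,Y_i)$ such that

$$
E_q(h\mid Z_i,X_i)=E_q(h\mid Z_i,Y_i)=0.
$$

We call a sum $\sum_i h_i$, with $h_i\in\mathcal M_i$, a *two-sided martingale estimating function*. The name is justified by (9) below.

LEMMA 1. *Let $q$ be rectangular over $p$. Then each $q_i$ is rectangular over $p$, and almost surely*

$$
(7)\qquad q(\mathbf X\mid\mathbf Y)=\prod_iq_i(X_i\mid Y_i),\qquad q(\mathbf Y\mid\mathbf X)=\prod_iq_i(Y_i\mid X_i).
$$

*In particular, $C_p(q)=\sum_iE_qC_p(q_i)$. Moreover, for every real function $b$ on $\mathcal X\times\mathcal Y$,*

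$$
(8)\qquad V_q\Big(\sum_ib(X_i,Y_i)\Big)\ge\sum_iE_qV_{q_i}(b).
$$

PROOF. Fix $Z_i$. Summing over $x_{>i}$ turns $f(\mathbf x)\prod_{j>i}p(x_j,y_j)$ into a function of $x_i$. Summing over $y_{<i}$ turns $g(\mathbf y)\prod_{j<i}p(x_j,y_j)$ into a function of $y_i$. Hence $q_i$ is rectangular.

For $0\le i\le n$, the factorization

$$
q(\mathbf x,\mathbf y)=\Big[f(\mathbf x)\prod_{j>i}p(x_j,y_j)\Big]\Big[g(\mathbf y)\prod_{j\le i}p(x_j,y_j)\Big]
$$

shows that $X_{>i}$ and $Y_{\le i}$ are independent given $(X_{\le i},Y_{>i})$. Introduce the increasing and decreasing filtrations

$$
\mathcal F_i=\sigma(X_{\le i},\mathbf Y),\qquad\mathcal G_i=\sigma(\mathbf X,Y_{\ge i}).
$$

The conditional independence at index $i-1$ shows that the law of $X_i$ given $\mathcal F_{i-1}$ is $q_i(\cdot\mid Y_i)$. At index $i$ it shows that the law of $Y_i$ given $\mathcal G_{i+1}$ is $q_i(\cdot\mid X_i)$. This proves (7). It also shows that every $h\in\mathcal M_i$ satisfies

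$$
(9)\qquad E_q(h\mid\mathcal F_{i-1})=0,\qquad E_q(h\mid\mathcal G_{i+1})=0.
$$

By the first identity, $\mathcal M_i$ is orthogonal to every $\psi(\mathbf Y)$, and to $\mathcal M_j$ and $b(X_j,Y_j)$ for $j<i$. By the second, it is orthogonal to every $\phi(\mathbf X)$, and to $b(X_j,Y_j)$ for $j>i$. Therefore the projection of

$$
\sum_jb(X_j,Y_j)-\phi(\mathbf X)-\psi(\mathbf Y)
$$

onto the orthogonal sum $\mathcal M_1\oplus\cdots\oplus\mathcal M_n$ is $\sum_ih_i^*$, where $h_i^*$ is the projection of $b(X_i,Y_i)$ onto $\mathcal M_i$.

Among the functions of $(Z_i,X_i,Y_i)$, the orthogonal complement of $\mathcal M_i$ consists of the sums $\phi(Z_i,X_i)+\psi(Z_i,Y_i)$. Thus $E_qh_i^{*2}=E_qV_{q_i}(b)$. Since projection does not increase the norm, (8) follows. $\square$

REMARK 1. The first centering in (9) already makes the spaces $\mathcal M_i$ orthogonal. With that centering alone, however, the $i$th projection would involve all the later terms $b(X_j,Y_j)$, because conditioning on a transcript makes the pairs dependent. The second centering removes those terms.

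## 3. Optimal estimation from compressed data.

3.1. *The information bound.* The following bound holds at every sample size. Matrices are compared in the nonnegative definite order.

THEOREM 1. *Consider a protocol with $r$ messages and rate $R$, without shared randomness. For each $\theta$ there is a $U\in\mathcal U_r$ such that*

$$
C(U)\le R\quad\text{and}\quad J_n\le nJ(U).
$$

PROOF. Let $K$ be uniform on $\{1,\dots,n\}$ and independent of everything else. Put

$$
(X,Y)=(X_K,Y_K),\qquad U=(K,Z_K,\Pi).
$$

We first check that $U\in\mathcal U_r$. The pair $(K,Z_K)$ is independent of $(X,Y)$, so the first sender can generate it and include it in the first message. Site A then draws $X_j$ from $p_\theta(\cdot\mid Y_j)$ for $j>K$, and site B draws $Y_j$ from $p_\theta(\cdot\mid X_j)$ for $j<K$. The completed samples have law $p_\theta^n$, and the sites run the given protocol on them. The private draws can be absorbed into the kernels. To do so, average the product of a site's first $m$ kernels over its private draws, and take ratios for successive $m$.

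Apply Lemma 1 to the law $q_\pi$ of the data given $\Pi=\pi$, and average over $\pi$. By (6) and (3),

$$
nC(U)=E\,C_p(q_\Pi)=I(\Pi;\mathbf X\mid\mathbf Y)+I(\Pi;\mathbf Y\mid\mathbf X)\le nR.
$$

For fixed $\pi$, the conditional mean of $S$ given $(\Pi,\mathbf Y)$ is a function of $\mathbf Y$. Hence (4), (8) and (6) give

$$
a'(nJ-J_n)a\ge E\,V_{q_\Pi}(a'S)\ge n\,a'\{J-J(U)\}a
$$

for every $a$. $\square$

With shared randomness, Theorem 1 applies to each value of $\omega$, and $J_n$ is the average of the resulting informations.

3.2. *Attainment of the bound.* The sum of an additive function over the sample is cheap to compute once both sites know the values of $U$. To provide these values we use the Poisson matching construction of Li and Anantharam [16], and we include its short proof.

LEMMA 2. *Let $U\in\mathcal U_r$ have $C_{\theta_0}(U)<R$, and let $t$ be a vector of additive functions. There are $\gamma>0$ and a neighborhood of $\theta_0$ with the following property. For all large $n$, some protocol with $r$ messages and rate $R$, deterministic given $\omega$, allows B to compute a statistic $T$, bounded by a constant times $n$, such that*

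$$
P_\theta\Big\{T\ne\sum_it(U_i,X_i,Y_i)\Big\}\le e^{-\gamma n}
$$

*throughout the neighborhood. Here the $(U_i,X_i,Y_i)$ are independent copies of $(U,X,Y)$ under every $\theta$.*

PROOF. Suppose first that a sender knows a probability function $P$ on a finite set and a receiver knows another one, $Q$. Let them share independent standard exponential variables $\xi_{u,l}$, $1\le l\le L$. The sender finds the pair $(u,l)$ minimizing $\xi_{u,l}/P(u)$ and sends $l$. The receiver chooses the $u'$ minimizing $\xi_{u',l}/Q(u')$.

The sender's $u$ has law $P$. The minimum $\tau$ is independent of $(u,l)$ and has mean $1/L$. Given $(u,l,\tau)$, each $\xi_{u',l}-\tau P(u')$ with $u'\ne u$ is standard exponential. An error requires $\xi_{u',l}\le Q(u')\tau P(u)/Q(u)$ for some $u'\ne u$. By a union bound, its probability given $u$ is at most $P(u)/\{LQ(u)\}$.

Let $P_j$ be the kernel of the $j$th message of $U$. Let $Q_j$ be the conditional law of that message under $\theta_0$, given the receiver's observation and the earlier messages. By the chain rule, $C_{\theta_0}(U)=\sum_jc_j$, where $c_j=E_{\theta_0}\log(P_j/Q_j)$. In round $j$ apply the construction to the $n$-fold products of $P_j$ and $Q_j$, with fresh exponential variables and $L_j=\lceil e^{n(c_j+\eta)}\rceil$. Here $\eta>0$ is so small that $\sum_j(c_j+\eta)<R$.

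Define the $U_i$ by an ideal run in which the receiver is always given the sender's choice. They have the stated law, and the actual run agrees with the ideal one until the first error. For $0<\lambda\le1$, the probability of an error in round $j$ of the ideal run is at most

$$
L_j^{-\lambda}\{E_\theta(P_j/Q_j)^\lambda\}^n.
$$

For a small fixed $\lambda$ we have $\log E_\theta(P_j/Q_j)^\lambda<\lambda(c_j+\eta/2)$ at $\theta_0$, and hence in a neighborhood. The error probability is therefore exponentially small there.

Finally, A appends to its last message the empirical distribution of its pairs $(U_i,X_i)$. This takes $O(\log n)$ nats and allows B to evaluate the sum. $\square$

For fixed $\theta_0$, $r$ and $R$, define

$$
\mathcal R_n(\delta)=\inf\ \sup_{|\theta-\theta_0|\le\delta}nE_\theta|\hat\theta-\theta|^2.
$$

The infimum is over all protocols with $r$ messages and rate $R$, and all estimators based on $(\omega,\Pi,\mathbf Y)$.

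THEOREM 2. *For $1\le r\le\infty$ and $R>0$,*

$$
(10)\qquad\lim_{c\to\infty}\liminf_{n\to\infty}\mathcal R_n(c/\sqrt n)=\lim_{\delta\to0}\limsup_{n\to\infty}\mathcal R_n(\delta)=v_r(\theta_0,R).
$$

*If $d=1$, the supremum of $J_n(\theta_0)/n$ over the same protocols converges to $J_r^*(\theta_0,R)$. The limit is unchanged if only deterministic protocols are allowed.*

PROOF. The first expression in (10) is at most the second. We bound the first from below and the second from above.

*Lower bound.* For $\theta$ close enough to $\theta_0$, both $p_\theta/p_{\theta_0}$ and its reciprocal are at most $1+\eta$, and $|s_\theta-s_{\theta_0}|\le\eta$. Keep the kernels of a protocol $U$ fixed. The quantity $a'\{J_\theta-J_\theta(U)\}a$ is the squared distance of $a's_\theta$ from the additive functions. Hence $J_\theta(U)-J_{\theta_0}(U)=O(\eta)$, uniformly in $U$. The formula

$$
I_\theta(U;X\mid Y)=\min_QE_\theta D\{P(\cdot\mid X,Y)\,\|\,Q(\cdot\mid Y)\}
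$$

and its counterpart for $I_\theta(U;Y\mid X)$ give $C_{\theta_0}(U)\le(1+\eta)C_\theta(U)$. Running $U$ with probability $1/(1+\eta)$, and sending nothing otherwise, removes this factor and changes $J_{\theta_0}(U)$ by $O(\eta)$.

Let $\mathcal J$ be the closure of $\{J_{\theta_0}(U):U\in\mathcal U_r,\ C_{\theta_0}(U)\le R\}$. It is compact, and it is convex by time sharing. By Theorem 1 and the preceding estimates, any average of $J_n(\theta)/n$ over $|\theta-\theta_0|\le c/\sqrt n$ is at most $\bar J+o(1)\mathrm{Id}$ for some $\bar J\in\mathcal J$, uniformly over protocols.

The van Trees inequality (see [7]) states that the Bayes mean squared error is at least $\operatorname{tr}(\int J_n\,d\mu+J_\mu)^{-1}$. Here $\mu$ is a prior with a smooth compactly supported density and finite Fisher information $J_\mu$. Scaling a fixed prior to the ball of radius $c/\sqrt n$ gives $J_\mu\le n\kappa c^{-2}\mathrm{Id}$ for a constant $\kappa$. Thus

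$$
\liminf_n\mathcal R_n(c/\sqrt n)\ge\min_{\bar J\in\mathcal J}\operatorname{tr}(\bar J+\kappa c^{-2}\mathrm{Id})^{-1}.
$$

By compactness, the right-hand side tends to $v_r(\theta_0,R)$ as $c\to\infty$.

*Upper bound.* We may assume that $v_r(\theta_0,R)<\infty$. By time sharing, the infimum in (5) can be restricted to $C(U)<R$. Take such a $U$ with $J(U)$ nonsingular, and put $t=J(U)^{-1}t_U$, everything being evaluated at $\theta_0$. The function $m(\theta)=E_\theta t$ vanishes at $\theta_0$, and its derivative there is $E(ts')=\mathrm{Id}$. It therefore has a local inverse that is $(1+\eta)$-Lipschitz on a small closed ball about zero.

Obtain $T$ from Lemma 2, project $T/n$ onto that ball, and apply $m^{-1}$. The resulting estimator satisfies

$$
nE_\theta|\hat\theta-\theta|^2\le(1+\eta)^2\operatorname{tr}\operatorname{Var}_\theta(t)+O(ne^{-\gamma n})
$$

uniformly near $\theta_0$. Since $\operatorname{Var}_{\theta_0}(t)=J(U)^{-1}$, this proves (10).

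*Fisher information.* Let $d=1$. Theorem 1 gives $J_n\le nJ_r^*$. Conversely, apply Lemma 2 with $t=t_U$, where $C(U)<R$ and $J(U)>0$. The Cauchy–Schwarz inequality gives

$$
J_n\ge\frac{\{E(TS)\}^2}{ET^2}=nJ(U)+o(1).
$$

Some fixed value of $\omega$ does at least as well as this average, and it defines a deterministic protocol. $\square$

REMARK 2. For $r=1$, the conditional laws $q_U$ have the form $q(x)p(y\mid x)$. Every finite mixture of such laws with mean $p$ comes from some $U\in\mathcal U_1$. By (6) and Carathéodory's theorem, $U$ need take no more than $|\mathcal X|+d(d+1)/2+1$ values. So (5) is then a finite-dimensional problem.

REMARK 3. For constant $U$, the matrix $J(U)$ is the zero-rate information of Amari [3]. For $U=X$ we have $J(U)=J$, so nothing is lost when $R\ge H(X\mid Y)$. For $r=1$, the attainability of $J(U)$ is essentially due to Han and Amari [13]. The main new assertion is that no protocol does better.

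**4. Testing close hypotheses.** Let $d=1$. Consider testing $\theta_0$ against a fixed $\theta$ from $(W,\mathbf Y)$, where $W$ is a function of $\mathbf X$ with at most $e^{nR}$ values. Let $\mathcal E(\theta)$ be the supremum of $\liminf_n(-n^{-1}\log\beta_n)$ over all sequences of encoders and tests whose type I error tends to zero, where $\beta_n$ is the type II error.

A bound on Fisher information does not in general control this exponent. However, Lemma 1 holds for every rectangular law, and this additional freedom suffices.

THEOREM 3. *For every $R>0$, as $\delta\to0$,*

$$
\mathcal E(\theta_0+\delta)=\tfrac12J_1^*(\theta_0,R)\,\delta^2+o(\delta^2).
$$

PROOF. *Lower bound.* Take $U\in\mathcal U_1$ with $C(U)<R$, and apply Lemma 2 with $t=t_U$ at $\theta_0$. Accept $\theta_0$ when $|T|\le n^{2/3}$. The type I error tends to zero. The type II error is at most

$$
e^{-\gamma n}+e^{|\delta|n^{2/3}}\big(E_{\theta_0+\delta}e^{-\delta t}\big)^n,
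$$

and $\log E_{\theta_0+\delta}e^{-\delta t}=-\delta^2J(U)/2+o(\delta^2)$. By Markov's inequality, some fixed $\omega$ multiplies neither error by more than three. Since $\gamma$ does not depend on $\delta$, the lower bound follows.

*Upper bound.* Let $D_n(\theta)$ be the divergence of the law of $(W,\mathbf Y)$ under $\theta_0$ from its law under $\theta$. By data processing, a test with type I error $\alpha_n$ satisfies $-(1-\alpha_n)\log\beta_n\le D_n(\theta)+\log2$. Also $D_n(\theta_0)=D_n'(\theta_0)=0$. It is therefore enough to prove that

$$
(11)\qquad\limsup D_n''(\theta)/n\le J_1^*(\theta_0,R)
$$

along every sequence of parameters $\theta\to\theta_0$, with arbitrary accompanying sample sizes and encoders.

Let $Q$ be the law obtained by drawing $(W,\mathbf Y)$ under $\theta_0$ and then drawing $\mathbf X$ from its conditional law under $\theta$. Then

$$
D(Q\|P_\theta)=D_n(\theta)\le nD(p_{\theta_0}\|p_\theta),
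$$

so $D_n(\theta)/n\to0$. Given $W$, the law $Q$ is rectangular over $p_\theta$. Let $\nu$ be the distribution of the random conditional law $q$ of $(X_K,Y_K)$ given $(K,Z_K,W)$ under $Q$, with $K$ uniform and independent. Let $\bar q$ be the mean of $\nu$. Differentiating the log-likelihood twice and applying (8), we get

$$
(12)\qquad\begin{aligned}\frac{D_n''(\theta)}n&=-E_{\bar q}\,\partial_\theta^2\log p_\theta-\frac1nE_Q\operatorname{Var}_Q(S_\theta\mid W,\mathbf Y)\\&\le-E_{\bar q}\,\partial_\theta^2\log p_\theta-\int V_q(s_\theta)\,d\nu(q).\end{aligned}
$$

Three constraints on $\nu$ are available. First, superadditivity and convexity of divergence give $D(\bar q\|p_\theta)\le D_n(\theta)/n$. Second, the chain rule and (7) give

$$
\int E_q\log\frac{q(Y\mid X)}{p_\theta(Y\mid X)}\,d\nu(q)\le\frac{D_n(\theta)}n.
$$

Third, $Q(\mathbf x\mid w,\mathbf y)=p_\theta^n(\mathbf x\mid\mathbf y)/P_\theta(w\mid\mathbf y)$ on its support, and $-E_{\theta_0}\log P_\theta(W\mid\mathbf Y)\le nR+D_n(\theta)$. Hence (7) also gives

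$$
\int H_q(X\mid Y)\,d\nu(q)\ge-E_{\bar q}\log p_\theta(X\mid Y)-R-\frac{D_n(\theta)}n.
$$

Pass to a subsequence that attains the upper limit in (11) and along which $\nu$ converges weakly to some $\nu_0$. All the integrands above are continuous in $q$ and converge uniformly as $\theta\to\theta_0$. So $\nu_0$ has mean $p_{\theta_0}$, is concentrated on laws $q(x)p_{\theta_0}(y\mid x)$, and satisfies

$$
\int H_q(X\mid Y)\,d\nu_0(q)\ge H_{\theta_0}(X\mid Y)-R.
$$

By Carathéodory's theorem we can replace $\nu_0$ by a finite mixture of such laws, preserving its mean and the integrals of $H_q(X\mid Y)$ and $V_q(s_{\theta_0})$. This mixture defines a $U\in\mathcal U_1$ with $C(U)\le R$. By (6), the right-hand side of (12) tends to $J(U)$. This proves (11). $\square$

**5. Comparing information with communication.** To evaluate the optimum for correlations, we need sharp lower bounds on $V_q(\mathbf X\cdot\mathbf Y)$. We prove one for binary pairs and deduce one for normal pairs by the central limit theorem. This route follows Gross [9], and a passage from binary to normal data is also used in [10].

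5.1. *Binary pairs.* Let $p(x,y)=(1+\rho xy)/4$ on $\{-1,1\}^2$, where $|\rho|<1$.

PROPOSITION 1. *Every law $q$ that is rectangular over $p$ satisfies*

$$
V_q(\mathbf X\cdot\mathbf Y)\ge n(1-\rho^2)-2C_p(q).
$$

PROOF. By Lemma 1 we may take $n=1$, and by continuity we may take $q>0$. Then

$$
q(x,y)=\frac{(1+\rho xy)(1+\alpha x)(1+\beta y)}{4(1+w)},\qquad|\alpha|,|\beta|<1,\quad w=\rho\alpha\beta.
$$

The functions orthogonal to all sums $\phi(x)+\psi(y)$ are the multiples of $xy/q(x,y)$. Projecting $XY$ onto this line gives

$$
(13)\qquad V_q(XY)=\frac{16}{\sum_{x,y}1/q(x,y)}=\frac{(1-\rho^2)(1-\alpha^2)(1-\beta^2)}{1-w^2}.
$$

Next, $q(x\mid y)/p(x\mid y)=(1+\alpha x)/(1+\rho\alpha y)$, and there is a symmetric formula for $y$ given $x$. Expand the logarithms, using $E_qX=(\alpha+\rho\beta)/(1+w)$ and $E_qY=(\beta+\rho\alpha)/(1+w)$. The result is

$$
(14)\qquad(1+w)C_p(q)=\sum_{m\ge1}(\alpha^{2m}+\beta^{2m})\frac{1-\rho^{2m}}{2m}\,b_m,
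$$

where $b_m=1/(2m-1)-w/(2m+1)>0$. Put $\kappa_m=(1+\rho^2+\cdots+\rho^{2m-2})/m$. By (13) and (14), the assertion is equivalent to

$$
(15)\qquad\sum_{m\ge1}(\alpha^{2m}+\beta^{2m})\kappa_mb_m\ge\frac{\alpha^2+\beta^2-\alpha^2\beta^2-w^2}{1-w}.
$$

If $w\le0$, the first term on the left is at least $\alpha^2+\beta^2$, which suffices.

If $w>0$, we may replace $\rho,\alpha,\beta$ by their absolute values. The inequality of the arithmetic and geometric means gives $\kappa_m\ge\rho^{m-1}$ and

$$
\alpha^{2m}+\beta^{2m}=2(\alpha\beta)^m+(\alpha^m-\beta^m)^2\ge(\alpha\beta)^{m-1}\{2\alpha\beta+m^2(\alpha-\beta)^2\}.
$$

Collecting powers of $w$ shows that $\sum_mw^{m-1}b_m=1$ and $\sum_mm^2w^{m-1}b_m=1/(1-w)$. The left-hand side of (15) is therefore at least

$$
2\alpha\beta+\frac{(\alpha-\beta)^2}{1-w}=\frac{\alpha^2+\beta^2-2w\alpha\beta}{1-w}.
$$

Since $2w\alpha\beta\le\alpha^2\beta^2+w^2$, (15) follows. $\square$

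5.2. *Normal pairs.* The definitions of $V_q$, $C_p$ and rectangularity extend to densities, with $\phi$ and $\psi$ square integrable. Let $\mathcal H(q)$ be the sum of the conditional differential entropies of $\mathbf X$ given $\mathbf Y$ and of $\mathbf Y$ given $\mathbf X$. A *normal envelope* is a bound of the form $A\exp\{-\varepsilon(|\mathbf x|^2+|\mathbf y|^2)\}$ with $\varepsilon>0$.

PROPOSITION 2. *Let $p$ be the standard bivariate normal density with correlation $\tau\in(-1,1)$. If $q$ is rectangular over $p$ and has a normal envelope, then*

$$
(16)\qquad\Big(\frac{1+\tau^2}{1-\tau^2}\Big)^2V_q(\mathbf X\cdot\mathbf Y)\ge n(1+\tau^2)+2\big[\mathcal H(q)-n\log\{2\pi e(1-\tau^2)\}\big].
$$

PROOF. Write $\tau=\tanh\zeta$ and $q=fgp^n$. Suppose first that $f$ and $g$ are Lipschitz, bounded and bounded away from zero. Let $\phi$ and $\psi$ be bounded and continuous.

Take $nM$ independent binary pairs, each with probability function $e^{\zeta xy}/(4\cosh\zeta)$, so that their correlation is $\tau$. Divide them into $n$ blocks of length $M$. Let $\mathbf X^M$ and $\mathbf Y^M$ be the vectors of block sums divided by $\sqrt M$. Consider the transform

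$$
\Lambda_M(z)=E_{\zeta+z}\big[(fe^{z\phi})(\mathbf X^M)\,(ge^{z\psi})(\mathbf Y^M)\big].
$$

Let $q^M$ be the binary law reweighted by $f(\mathbf X^M)g(\mathbf Y^M)$ and normalized. By Proposition 1,

$$
(17)\qquad(\log\Lambda_M)''(0)=\operatorname{Var}_{q^M}\Big(\sum_{j=1}^{nM}x_jy_j+\phi+\psi\Big)-nM(1-\tau^2)\ge-2C(q^M),
$$

where $C(q^M)$ is computed relative to the binary law.

We now let $M\to\infty$. For binary data with correlation $\varrho$, the Walsh expansion reads $E\{F(\mathbf x)G(\mathbf y)\}=\sum_B\varrho^{|B|}\hat F(B)\hat G(B)$. By the Cauchy–Schwarz inequality, the $\Lambda_M$ are therefore holomorphic and uniformly bounded on a complex disc about zero on which $|\tanh(\zeta+z)|<1$. For real $z$, the central limit theorem gives $\Lambda_M(z)\to\Lambda(z)$, the corresponding normal expectation. By Vitali's theorem, the derivatives at zero converge as well.

The quantity $C(q^M)$ is the $q^M$-expectation of

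$$
\log\frac{f(\mathbf X^M)}{E\{f(\mathbf X^M)\mid\mathbf y\}}+\log\frac{g(\mathbf Y^M)}{E\{g(\mathbf Y^M)\mid\mathbf x\}},
$$

where the conditional expectations refer to the unweighted law. Given $\mathbf y$, the variables $x_j-\tau y_j$ are independent, centered and bounded by 2, with variance $1-\tau^2$. So the conditional law of $\mathbf X^M-\tau\mathbf Y^M$ tends to $N(0,(1-\tau^2)\mathrm{Id})$ in the bounded Lipschitz metric, uniformly in $\mathbf y$. The same holds with the two samples exchanged. It follows that $C(q^M)\to C_p(q)$. With $\ell=\log p^n$, the limit of (17) is

$$
(18)\qquad\operatorname{Var}_q(\partial_\zeta\ell+\phi+\psi)+E_q\partial_\zeta^2\ell\ge-2C_p(q).
$$

Put $\Gamma=(|\mathbf X|^2+|\mathbf Y|^2)\cosh2\zeta-2\,\mathbf X\cdot\mathbf Y\sinh2\zeta$. Direct calculation gives

$$
\begin{aligned}
\partial_\zeta\ell&=n\tau-\tfrac12(|\mathbf X|^2+|\mathbf Y|^2)\sinh2\zeta+\mathbf X\cdot\mathbf Y\cosh2\zeta,\\
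\partial_\zeta^2\ell&=n(1-\tau^2)-\Gamma,\\
C_p(q)&=-\mathcal H(q)+n\log\{2\pi(1-\tau^2)\}+\tfrac12E_q\Gamma.
\end{aligned}
$$

The terms in $\Gamma$ cancel in (18). What remains says that $\operatorname{Var}_q(\partial_\zeta\ell+\phi+\psi)$ is at least the right-hand side of (16).

This last inequality is preserved when densities converge almost everywhere under a common normal envelope, because moments and joint and marginal entropies then converge by dominated convergence. Bounded measurable $f$ and $g$ are almost everywhere limits of uniformly bounded functions of the kind treated above. General $f$ and $g$ are limits of $\min(f,k)$ and $\min(g,k)$. After normalization, each of these two approximations has a common envelope. Hence the inequality holds for every $q$ in the statement.

Finally, take the infimum over $\phi$ and $\psi$. Bounded continuous functions are dense in $L^2$ of each marginal, so the infimum is $\cosh^2(2\zeta)\,V_q(\mathbf X\cdot\mathbf Y)$. This is the left-hand side of (16). $\square$

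**6. Examples.** In both examples the unknown parameter is the correlation $\rho\in(-1,1)$, and the marginal laws are known.

EXAMPLE 1. *Binary correlation.* For the model of Section 5.1, $s=(XY-\rho)/(1-\rho^2)$ and $J=1/(1-\rho^2)$. By (6) and Proposition 1, every $U\in\mathcal U_\infty$ satisfies

$$
(19)\qquad J(U)\le\frac{2C(U)}{(1-\rho^2)^2}.
$$

For $r=1$ the optimum can be found at every rate. The conditional laws then have $\beta=0$ and $\alpha=E(X\mid U)$. Let $h(\alpha)$ be the entropy of a random sign with mean $\alpha$. By (13) and (14),

$$
J(U)=\frac{E\alpha^2}{1-\rho^2},\qquad C(U)=E\sum_{m\ge1}\frac{(1-\rho^{2m})\alpha^{2m}}{2m(2m-1)}=E\{h(\rho\alpha)-h(\alpha)\}.
$$

The series is increasing and convex in $\alpha^2$. By Jensen's inequality it is best to keep $|\alpha|$ constant, which is achieved by passing $X$ through a binary symmetric channel. Thus

$$
v_1(\rho,R)=\frac{1-\rho^2}{\alpha_R^2},\qquad\text{where }\alpha_R\in(0,1]\text{ solves }\ h(\rho\alpha)-h(\alpha)=\min\{R,h(\rho)\}.
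$$

This solves, in the limit of large samples, the problem discussed by Amari [4] in which one of the two binary samples is fully observed.

EXAMPLE 2. *Normal correlation.* Let the pairs be standard bivariate normal, so that $J=(1+\rho^2)/(1-\rho^2)^2$. We show that (10) holds for every $1\le r\le\infty$, with

$$
(20)\qquad v_r(\rho,R)=(1-\rho^2)^2\Big\{\frac1{1+\rho^2}+\frac1{e^{2R}-1}\Big\}.
$$

Relations (2)–(4) remain valid for this model. The score $s$ equals $J\cdot XY$ plus a function of $X$ and a function of $Y$. For fixed $\omega$, therefore,

$$
J_n\le nJ-J^2E\,V_{q_\Pi}(\mathbf X\cdot\mathbf Y),\qquad E\,\mathcal H(q_\Pi)\ge n\log\{2\pi e(1-\rho^2)\}-nR.
$$

Put

$$
\tau=\rho e^{-R},\qquad c^2=e^R\,\frac{1-\tau^2}{1-\rho^2}.
$$

Then $\rho/\{c^2(1-\rho^2)\}=\tau/(1-\tau^2)$. So the law of $(c\mathbf X,c\mathbf Y)$ given $\Pi$ is rectangular over the normal density with correlation $\tau$, and it has a normal envelope. The scaling multiplies $V_q(\mathbf X\cdot\mathbf Y)$ by $c^4$ and adds $n\log c^2$ to $\mathcal H(q)$. Our choice of $c$ makes the mean of the square bracket in (16) nonnegative. Hence

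$$
E\,V_{q_\Pi}(\mathbf X\cdot\mathbf Y)\ge\frac{n(1-\tau^2)^2}{c^4(1+\tau^2)}=\frac{n(1-\rho^2)^2}{e^{2R}+\rho^2}.
$$

It follows that, for every $n$ and every protocol of rate $R$,

$$
(21)\qquad J_n\le nJ\,\frac{e^{2R}-1}{e^{2R}+\rho^2}.
$$

The right-hand side is $n$ divided by the expression in (20), and it is continuous in $\rho$. The van Trees inequality now gives the lower bound on the risk.

For the upper bound, let $U=X+\sigma N$, with $N$ an independent standard normal variable. Consider the estimating function

$$
t=s(X,Y)+J(U-X)(Y-\rho X).
$$

The terms in $XY$ cancel, so $t$ is additive. Moreover, $E(ts)=J$ and $Et^2=J+J^2\sigma^2(1-\rho^2)$.

Replace $X$ and $Y$ by versions $\hat X$ and $\hat Y$ quantized on finitely many intervals, and replace $U$ by a quantized version $\hat U$ of $\hat X+\sigma N$. The model for $(\hat X,\hat Y)$ satisfies the assumptions of Section 2.1, and its score is $E(s\mid\hat X,\hat Y)$. Refine the quantizers so that all three variables converge in $L^4$. Then $\hat t=t(\hat U,\hat X,\hat Y)$ converges to $t$ in $L^2$, and

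$$
\frac1{J(\hat U)}\le\frac{E\hat t^{\,2}}{\{E(\hat ts)\}^2}\longrightarrow\frac1J+\sigma^2(1-\rho^2).
$$

By data processing and the maximum entropy property of the normal law,

$$
C(\hat U)\le\frac12\log\Big\{1+\frac{E(\hat X-\rho\hat Y)^2}{\sigma^2}\Big\}\longrightarrow\frac12\log\Big(1+\frac{1-\rho^2}{\sigma^2}\Big).
$$

Apply Theorem 2 to the quantized model, and let $\sigma^2$ decrease to $(1-\rho^2)/(e^{2R}-1)$. This proves (20), and only one message has been used.

The first term of (20) is the variance with complete data, and the second is the exact price of compression. For comparison, the estimator of Zhang and Berger [22] has asymptotic variance $1+\rho^2+(1-\rho^2)/(e^{2R}-1)$, which is larger whenever $\rho\ne0$.

Letting the rate tend to zero in the two examples closes the gap in (1).

COROLLARY 1. *In either example, let $\mathcal S_k(\delta)$ be the minimax mean squared error over $|\rho-\rho_0|\le\delta$, when the sample size and the number of messages are arbitrary and there are at most $2^k$ transcripts. Then*

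$$
\lim_{\delta\to0}\liminf_{k\to\infty}k\,\mathcal S_k(\delta)=\lim_{\delta\to0}\limsup_{k\to\infty}k\,\mathcal S_k(\delta)=\frac{(1-\rho_0^2)^2}{2\log2}.
$$

PROOF. Every such protocol has rate $R=(k\log2)/n$ and satisfies

$$
J_n(\rho)\le\frac{2k\log2}{(1-\rho^2)^2}.
$$

In the binary case this follows from Theorem 1 and (19). In the normal case it follows from (21), because $(e^{2R}-1)/(e^{2R}+\rho^2)$ is concave for $R\ge0$, vanishes at zero and has slope $2/(1+\rho^2)$ there. The van Trees inequality gives the lower bound.

For the upper bound, fix $R$, take $n=\lfloor(k\log2)/R\rfloor$ and use one message. By (10), the upper limit is at most $Rv_1(\rho_0,R)/\log2$. In both examples, $Rv_1(\rho_0,R)\to(1-\rho_0^2)^2/2$ as $R\to0$. $\square$
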